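# Sharp o-minimality of Noetherian, log-Noetherian and Pfaffian functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Bézout bound, polynomial in the degree, for arbitrary systems of Noetherian and log-Noetherian equations. We also prove that the Pfaffian closure of a sharply o-minimal structure is sharply o-minimal. We deduce Binyamini's conjecture that $\mathbb R_{\rm LN,PF}$ is sharply o-minimal, and with it the conjectures of Binyamini and Novikov on restricted Noetherian functions and on Q-functions. The main tool is a degree count by induction over boundary pieces. One step also applies the Petrov trick, as used by Binyamini and Dor for Abelian integrals.

## 1. Introduction

Call an o-minimal expansion of the real field *sharp*, or *sharply o-minimal*, if its definable sets are exhausted by collections $\Omega_{F,D}$, increasing in the *format* $F$ and the *degree* $D$, with the following properties.

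- **(S1)** A subset of $\mathbb R$ in $\Omega_{F,D}$ has at most $\operatorname{poly}_F(D)$ connected components.
- **(S2)** If $X\subset\mathbb R^n$ lies in $\Omega_{F,D}$, then $n\le F$. Its complement, its projection to $\mathbb R^{n-1}$, $X\times\mathbb R$ and $\mathbb R\times X$ lie in $\Omega_{F+1,D}$.
- **(S3)** If $X_i\in\Omega_{F,D_i}$, then $X_1\cup X_2$ and $X_1\cap X_2$ lie in $\Omega_{F+1,D_1+D_2}$.
- **(S4)** $\{P=0\}\in\Omega_{n,\deg P}$ for every $P\in\mathbb R[x_1,\dots,x_n]$.

Here $\operatorname{poly}_F$ is a polynomial depending only on $F$. These are the "presharp" axioms of Binyamini, Novikov and Zak. By their main theorem [BNZ], such a filtration can be replaced, with polynomial loss in the degree, by one that satisfies their strongest axioms and has sharp cell decomposition. So the variants define the same class of structures. Reducts of sharp structures are sharp.

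Binyamini and Novikov conjectured that the structures generated by restricted Noetherian functions and by Q-functions are sharp [BN2, Conjectures 29 and 33]. Binyamini extended the conjecture to $\mathbb R_{\rm LN,PF}$, the structure generated by unrestricted Pfaffian functions over the log-Noetherian structure $\mathbb R_{\rm LN}$ [B2, §1.9].

### Previous results

Khovanskii proved polynomial Bézout bounds for Pfaffian functions [Kh]. For Noetherian functions the following was known.

- The multiplicity of one isolated solution is polynomially bounded (Gabrielov–Khovanskii [GK]).
- In one variable, the number of zeros has an iterated exponential bound (Novikov–Yakovenko [NY]).
- In one variable and over number fields, there are polynomial bounds under extra hypotheses: constructible orbits (Binyamini [B1]), or a global D-property, with dependence on the height (Binyamini–Salant [BS]).
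- In general there is a primitive recursive bound, and $\mathbb R_{\rm LN,PF}$ is effectively o-minimal (Binyamini [B2]).

Sharpness was known for restricted Pfaffian functions [BV, BNZ]. Recently Binyamini, Carmon and Novikov proved it for exponential expansions of analytically generated sharp structures, and hence for $\mathbb R_{\exp}$ [BCN]. It remained open for the unrestricted Pfaffian structure $\mathbb R_{\rm Pfaff}$.

### New results

A semialgebraic set has *degree at most $D$* if it is a Boolean combination of at most $D$ sign conditions on polynomials of degree at most $D$.

**Theorem 1.** *Let $B\subset\mathbb R^n$ be an open cube of side $R$. Let $f:B\to\mathbb R^N$ be an analytic solution of*
$$\partial f/\partial x_j=g_j(x,f),\qquad j=1,\dots,n,$$
*where the $g_j(x,y)$ are polynomial maps of degree at most $D$, with $D\ge2$. Let $\Lambda\ge1$ bound $|g_j|$ and $\|\partial g_j/\partial y\|$ within distance $1$ of the graph of $f$. Then the graph meets any semialgebraic set of degree at most $D$ in at most*
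$$(1+\Lambda R)^nD^{c(n,N)}$$
*connected components.*

For $R\le1/\Lambda$ the bound depends only on $n,N,D$. This gives a polynomial form of Khovanskii's local conjecture [GK; B2, Conjecture 1], the complex case following by taking real and imaginary parts.

**Theorem 2.** *The Pfaffian closure of a sharp structure is sharp.*

**Theorem 3.** *The structure $\mathbb R_{\rm LN}$ is sharp. Hence so are its Pfaffian closure and the reducts $\mathbb R_{\rm LN,PF}$, $\mathbb R_{\rm LN,exp}$ and $\mathbb R_{\rm Pfaff}$ of that closure.*

By [B2], $\mathbb R_{\rm LN,exp}$ defines restricted Noetherian functions, Q-functions, and period maps of polarized variations of $\mathbb Z$-Hodge structure. So Theorem 3 proves all three conjectures and places period maps in a sharp structure. Theorems 2 and 3 assert the existence of a filtration. We do not compute formats or optimize exponents.

### Method

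Binyamini and Dor [BD], following Petrov and Khovanskii, obtain good dependence on the degree of polynomial multipliers by keeping those polynomials out of the differential system. They write the number of zeros as a winding number. On each boundary arc they bound the winding by the number of times the function meets a suitable line, which is a smaller problem of the same kind. This is the *Petrov trick*. Reflection keeps real and imaginary parts inside their class of functions.

The degree count in §3 resembles this: it is an induction for maps to $\mathbb R^k$, attaching a cone to every flag of boundary pieces. In §4 the Petrov trick takes us across logarithmic singularities. Section 5 converts Bézout bounds into sharpness. Section 6 applies this criterion, using reflection to pass from complex to real equations.

## 2. Conventions

Given input of complexity $(F,D)$, a number is *controlled* if it is at most $\operatorname{poly}_F(D)$. A set is *controlled* if it has complexity $(O_F(1),\operatorname{poly}_F(D))$.

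In a sharp structure, a formula of bounded length with real parameters, applied to controlled sets, defines a controlled set. This covers closures, $C^1$ loci, tangent bundles and partitions by rank. For semialgebraic sets in a bounded number of variables, "controlled" means of degree $D^{O(1)}$. In that setting cylindrical decompositions and connected components are also controlled [BPR].

Manifolds are embedded and of pure dimension, but may be disconnected. We write $\operatorname{fr}M=\overline M\setminus M$. We use standard o-minimal dimension theory and $C^1$ stratification [vdD1, DM].

**Lemma 2.1.** *In a sharp structure, let $M\subset\mathbb R^m$ be a controlled $C^1$ manifold with a controlled field of nonzero subspaces $\mathfrak d_x\subset T_xM$. There is a controlled $M'\subset M$, with $\dim M'<\dim M$, that meets every nonempty $C^1$ manifold $L$ which is closed in $M$ and has $T_xL=\mathfrak d_x$.*

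*Proof.* Put $\varphi_a(x)=\operatorname{dist}(x,\operatorname{fr}M)^{-1}+|x-a|^2$, omitting the first term if the frontier is empty. This function is proper on $M$, so it attains a minimum on $L$. It is $C^1$ outside a lower-dimensional set $M_0$ independent of $a$.

For $x\notin M_0$, the condition $d\varphi_a|_{\mathfrak d_x}=0$ confines $a$ to a proper affine subspace. So for generic $a$ it holds only on a lower-dimensional subset of $M$. Let $M'$ be the union of that subset and $M_0$. ∎

## 3. A degree count in higher dimension

**Proposition 3.1.** *For all $m,k$ there is $c$ with the following property. Let $M\subset\mathbb R^m$ be a bounded semialgebraic $C^1$ manifold of dimension $k$. Let $\omega$ be a polynomial $\mathbb R^k$-valued one-form that is injective on each $T_pM$. Suppose both have degree at most $D$, with $D\ge2$. Let $\pi$ be a smooth map from a neighbourhood of $\overline M$ to $\mathbb R^k$ such that*
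$$|d\pi(u)-\omega(u)|\le D^{-c}|\omega(u)|\qquad(u\in TM).\tag{1}$$
*Then every fibre of $\pi|_M$ has at most $D^c$ points.*

No lower bound on $\omega|_{TM}$ is assumed. This is what makes Theorem 1 uniform near non-isolated intersections.

*Proof.* We induct on $k$. For $k=0$, the set $M$ has a controlled number of points. Let $k\ge1$, and orient $M$ by $\omega$. By (1), $\pi|_M$ is an orientation-preserving local diffeomorphism.

**Step 1: boundary pieces.** For $j=k,\dots,0$ we construct a finite family $\mathcal T_j$ of disjoint oriented semialgebraic $C^1$ manifolds of dimension $j$, starting from $\mathcal T_k=\{M\}$. Each $\tau\in\mathcal T_j$ with $j<k$ receives a unit vector $v_\tau\in\mathbb R^k$. The construction does not involve $\pi$ or $c$.

A *flag ending at $\tau_j$* is a sequence $\phi=(\tau_k,\dots,\tau_j)$ with $\tau_i\in\mathcal T_i$ and $\tau_{i-1}\subset\operatorname{fr}\tau_i$. Put $S_\phi=\operatorname{span}(v_{\tau_j},\dots,v_{\tau_{k-1}})$. We require the following.

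**(a)** The pieces and their number are controlled, and $T\tau\subset\overline{TM}$ for each piece $\tau$.

**(b)** For $\tau\in\mathcal T_j$ we have $\partial[\tau]=\sum_{\rho\in\mathcal T_{j-1}}[\tau:\rho]\,[\rho]$ as currents. The integers $[\tau:\rho]$ have controlled absolute value and vanish unless $\rho\subset\operatorname{fr}\tau$.

**(c)** For each flag ending at $\tau_j$ we have $\dim S_\phi=k-j$ and
$$\operatorname{dist}(\omega(u),S_\phi)\ge\kappa_j|\omega(u)|\qquad(u\in T\tau_j),$$
where $1/\kappa_j$ is controlled.

Take $\kappa_k=1$, and suppose $\mathcal T_{j+1}$ has been constructed. Let $Y$ be the union of the frontiers of its members. It is compact and has dimension at most $j$.

At a point $x$ where $Y$ is a $C^1$ manifold of dimension $j$, consider the subspaces $\omega(T_xY)+S_\phi$ for all flags $\phi$ ending in $\mathcal T_{j+1}$. Each has dimension at most $k-1$, and their number is controlled. The $2\gamma$-neighbourhood of a hyperplane occupies a fraction $O(\gamma)$ of the unit sphere. So there is $\gamma\in(0,1)$, with $1/\gamma$ controlled, such that a fixed $\gamma$-net of the sphere, of controlled size, always contains a vector at distance at least $\gamma$ from all these subspaces. Let $v(x)$ be the first such vector. This is a controlled semialgebraic function with finitely many values.

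Remove from $Y$ a controlled closed set of dimension less than $j$, so that each component $\rho$ of the remainder has these properties:

- it is an orientable $C^1$ manifold of dimension $j$ on which $v(x)$ is a constant $v_\rho$;
- for each $\tau\in\mathcal T_{j+1}$, either $\rho\cap\operatorname{fr}\tau=\emptyset$, or $\rho\subset\operatorname{fr}\tau$ and $T\rho\subset\overline{T\tau}$.

This is possible by cylindrical decomposition, because the last inclusion is a first-order condition and holds generically by Whitney's condition (a). Orient these components arbitrarily. They form $\mathcal T_j$, and (a) holds.

The boundary of $[\tau]$ is an integral semialgebraic cycle supported on $\operatorname{fr}\tau$ [H]. Since $\rho$ is connected and open in $Y$, this cycle has constant multiplicity on $\rho$. At a generic point of $\rho$, each local sheet of $\tau$ contributes $\pm1$. The number of sheets is at most the number of components of the intersection of $\tau$ with a small ball, which is controlled. This proves (b).

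For (c), extend a flag $\phi$ by $\rho$. For $u\in T\rho$, $s\in S_\phi$ and $t\in\mathbb R$, put $e=|\omega(u)+s+tv_\rho|$. The choice of $v_\rho$ gives $e\ge\gamma|t|$. Property (c) for $\phi$ passes to $T\rho$ by continuity and gives $e\ge\kappa_{j+1}|\omega(u)|-|t|$. So we may take $\kappa_j=\gamma\kappa_{j+1}/2$.

**Step 2: a cycle.** For a flag $\phi$ ending at $\tau_j$, let $w_\phi=\prod_{i>j}[\tau_i:\tau_{i-1}]$. Let $C_\phi$ be the oriented cone generated by the ordered list $v_{\tau_j},\dots,v_{\tau_{k-1}}$. Set
$$K_\tau=\sum_{\phi\text{ ending at }\tau}w_\phi C_\phi,\qquad K_M=[0].$$
The boundary of a cone is
$$\partial C(a_1,\dots,a_r)=\sum_i(-1)^iC(a_1,\dots,\widehat{a_i},\dots,a_r).$$
In $\partial K_\rho$, the terms omitting the vector of an intermediate piece $\tau_i$ cancel. Indeed, $\partial\partial=0$ gives $\sum_{\tau_i}[\tau_{i+1}:\tau_i][\tau_i:\tau_{i-1}]=0$. Therefore
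$$\partial K_\rho=-\sum_\tau[\tau:\rho]K_\tau.$$
Put $\epsilon_k=1$ and $\epsilon_{j-1}=(-1)^{j-1}\epsilon_j$. By the product rule,
$$Z=\sum_j\epsilon_j\sum_{\tau\in\mathcal T_j}[\tau]\times K_\tau$$
is a closed $k$-current.

The map $\Phi(p,v)=\pi(p)+v$ is proper on $\overline M\times\mathbb R^k$. So $\Phi_*Z$ is a closed $k$-current on $\mathbb R^k$, and hence equals $d\,[\mathbb R^k]$ for a constant $d$. Let $m_\phi(y)$ be the signed number of preimages of $y$ in $\tau_j\times C_\phi$. By the area formula, for almost every $y$,
$$d=\#\bigl(M\cap\pi^{-1}(y)\bigr)+\sum_{\phi\ne(M)}\pm w_\phi m_\phi(y).\tag{2}$$

**Step 3: estimates.** For $j\ge1$, the image of $\tau_j\times C_\phi$ lies within bounded distance of the proper subspace $S_\phi$. Choose a generic $y$ outside all these images. Then only flags ending at points contribute to (2), each with $|m_\phi(y)|\le1$. So $|d|$ is controlled.

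Now fix a flag $\phi$ ending at $\tau\in\mathcal T_j$, with $j<k$. By (a), inequality (1) holds on $T\tau$. Let $\tau^\circ$ be the open subset where $\omega|_{T\tau}$ is injective. Outside $\tau^\circ$, (1) shows that $d\pi|_{T\tau}$ is not injective. So the preimages of a regular value of $\Phi|_{\tau\times C_\phi}$ lie over $\tau^\circ$.

Let $q$ be the orthogonal projection onto $S_\phi^\perp\cong\mathbb R^j$. These preimages inject into a fibre of $q\pi|_{\tau^\circ}$. By (c), $q\omega$ is injective on $T\tau^\circ$, and
$$|d(q\pi)(u)-q\omega(u)|\le D^{-c}\kappa_j^{-1}|q\omega(u)|.$$
For large $c$ the induction hypothesis applies. It gives a controlled bound on $|m_\phi(y)|$ that does not depend on $c$.

Thus, for large $c$, (2) bounds almost every fibre of $\pi|_M$ by $D^c$. Since $\pi|_M$ is a local diffeomorphism, the same bound holds for every fibre. ∎

### Proof of Theorem 1

Let $\Gamma$ be the graph of $f$ and $X$ the semialgebraic set. Put
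$$\xi_j=\partial_{x_j}+g_j\cdot\partial_y,\qquad \omega=dy-\sum_jg_j\,dx_j.$$

**Integrability.** There is a variety $W\subset\mathbb C^{n+N}$ of controlled degree that contains $\Gamma$, is invariant under the $\xi_j$, and on which the brackets $[\xi_i,\xi_j]$ vanish (compare [GK]).

To see this, start with $W=\mathbb C^{n+N}$. Suppose an irreducible $W\supset\Gamma$ of degree $d$ fails one of the two conditions. If a bracket does not vanish on $W$, take one of its nonvanishing coefficients. If $\xi_j$ is not tangent to $W$, take $\xi_jQ$, where $Q$ is the reduced equation of a generic linear projection of $W$ to a hypersurface. In both cases we obtain a polynomial of degree at most $d+2D$ that vanishes on $\Gamma$ but not on $W$.

Intersect $W$ with its zero set and take an irreducible component containing $\Gamma$. One exists because $f$ is analytic and $B$ is connected. The process stops after at most $N$ steps, and Bézout's inequality controls the degree.

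**A first integral.** Fix a large number $K=D^{O(1)}$. Divide $B$ into $O((1+\Lambda KR)^n)$ cubes $B'$ of side at most $1/(C\Lambda K)$, where $C=C(n,N)$ is large. Let $x_0$ be the centre of $B'$ and $y_0=f(x_0)$. Put
$$V=X\cap W\cap\bigl(B'\times\{|y-y_0|<1/4\}\bigr).$$

For $a=x-x_0$, consider the equation
$$Y'(t)=\sum_i a_ig_i(x_0+ta,Y(t)).$$
Define $\pi(x,y)=Y(0)$, where $Y$ is the solution with $Y(1)=y$. By Gronwall's inequality, $\pi$ is defined and analytic near $\overline V$, and $H=\partial\pi/\partial y$ satisfies $\|H-I\|\le1/K$. The part of $\Gamma\cap X$ over $B'$ is exactly $V\cap\pi^{-1}(y_0)$.

With $Y(0)$ held fixed, the function $w(t)=\partial Y/\partial a_j-tg_j$ satisfies
$$w'=\Bigl(\sum_i a_i\,\partial_yg_i\Bigr)w+t\sum_i a_i(\xi_jg_i-\xi_ig_j),\qquad w(0)=0.$$
If $(x,y)\in W$, the whole path lies in $W$, so $w=0$. Thus $\xi_j\pi=0$ at points of $V$. Equivalently,
$$d\pi=H\omega\quad\text{at every point of }V.\tag{3}$$

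**Counting.** Partition $V$ into $O(1)$ controlled $C^1$ manifolds $M$ on which $\omega|_{TM}$ has constant rank. Suppose its kernel is nonzero. By (3) and the constant rank theorem, the components of the fibres of $\pi|_M$ are closed submanifolds of $M$ whose tangent spaces are this kernel. Replace $M$ by the set $M'$ of Lemma 2.1, and repeat.

We obtain $O(1)$ controlled manifolds $M\subset V$, with $\omega|_{TM}$ injective, whose union meets every component of every fibre of $\pi|_V$. Cover each of them by $O(1)$ controlled open subsets on which some coordinate projection $q:\mathbb R^N\to\mathbb R^{\dim M}$ satisfies $|\omega(u)|\le O(1)|q\omega(u)|$.

The degree bounds for these sets do not depend on $K$. So for a suitable $K=D^{O(1)}$, Proposition 3.1 applies to $q\pi$ and $q\omega$, by (3). Each cube $B'$ therefore contributes $D^{O(1)}$ components. Summing over the cubes proves the theorem. ∎

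## 4. Logarithmic singularities

### 4.1. LN cells

We recall the definitions of [B2, §2], deleting point fibres. An LN cell $\mathcal C\subset\mathbb C^\ell$ is built by successively imposing one of the conditions
$$|z_j|<|r_j|,\qquad 0<|z_j|<|r_j|,\qquad |r_j^-|<|z_j|<|r_j|.$$
The radii are nowhere vanishing LN functions of the preceding variables, with $|r_j^-|<|r_j|$.

In the first case $r_j$ is constant, and the *flat coordinate* is $\zeta_j=z_j/r_j$. In the other cases we call $z_j$ *thin* and put $\zeta_j=\log z_j$. An *LN chain* is a bounded holomorphic map $f:\mathcal C\to\mathbb C^N$ with $\partial f/\partial\zeta_j=g_j(f)$ for polynomial maps $g_j$. An *LN function* is a polynomial in a chain. By enlarging chains, we assume that all coordinates and radii are entries of $f$.

Let $u=(u_1,\dots,u_q)$ list the functions $u_j^+=z_j/r_j$ and, for annuli, $u_j^-=r_j^-/z_j$. Write $|u|=\max_i|u_i|$ and $\Delta_b=\{u\in\mathbb C^q:|u|<b\}$.

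For $b>1$, the *extension* $\mathcal C_b$, when it exists, is the LN cell obtained by continuing the radii and replacing $|u|<1$ by $|u|<b$. The continued radii must remain nonzero and satisfy $|r_j^-|<|r_j|$. In [B2] this cell is denoted $\mathcal C^{1/b}$.

The structure $\mathbb R_{\rm LN}$ is generated by real LN functions on extensions of real cells $\mathcal C$, restricted to the real part of $\mathcal C$. We shall prove sharpness of the structure generated by all the complex graphs $f|_{\mathcal C}$, where $f$ is a chain on an extension of $\mathcal C$. This structure contains $\mathbb R_{\rm LN}$.

The next facts are in the spirit of [BN1].

**Lemma 4.1.** *Let $f$ be a chain on $\mathcal C_b$, and let $1\le a<a'\le b$.*

1. *Every bounded holomorphic function on $\mathcal C_b$ is the pullback by $u$ of a holomorphic function on $\Delta_b$. The map $u$ identifies $\mathcal C_b$ with $\mathcal X\setminus\{e=0\}$, where $\mathcal X\subset\Delta_b$ is analytic and $e$ is a product of coordinates.*
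2. *The restriction $f|_{\mathcal C_a}$ is definable in $\mathbb R_{\rm an}$.*
3. *For some $\rho\in(0,1]$, every flat polydisc of radius $\rho$ centred in $\mathcal C_a$ lies in $\mathcal C_{a'}$.*

*Proof.* (1) We induct on $\ell$, allowing extra variables in discs of radius $b$, and assuming boundedness only after $b$ is replaced by any smaller number. The Laurent expansion in $z_\ell$ is a power series in $u_\ell^+$ plus, for an annulus, a power series in $u_\ell^-$. By Cauchy's estimates, both define holomorphic functions on the base times a disc of radius $b$, with the same boundedness property. Apply induction.

Define $\mathcal X$ by the equations $u_j^+u_j^-=r_j^-/r_j$. Their right sides are bounded, so they are holomorphic in the preceding $u$-variables. Let $e$ be the product of the $u_j^+$ belonging to punctured discs. The inverse of $u$ is given successively by $z_j=u_j^+r_j$.

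(2) This follows from (1) by induction on $\ell$.

(3) We induct on $\ell$. Let $\mathcal C'$ be the base and choose $a<a_1<a_2<a'$. For some $\rho_1\le1$, flat $\rho_1$-polydiscs centred in $\mathcal C'_a$ lie in $\mathcal C'_{a_1}$, and those centred in $\mathcal C'_{a_1}$ lie in $\mathcal C'_{a_2}$.

Let $r$ be a radius of the last fibre. By (2) and uniform finiteness, there is $p$ such that, on every coordinate disc of these polydiscs, $r$ is constant or at most $p$-valent. Hence the image of $\log r$ contains no $p+1$ points congruent modulo $2\pi i$. Bloch's theorem now bounds the flat derivatives of $\log r$ on $\mathcal C'_{a_1}$. The claim follows for small $\rho$. ∎

A *datum* is a triple $(\mathcal C,b,f)$, where $f$ is a chain on $\mathcal C_{b'}$ for some $b'>b>1$. A *basic equation* has the form $z_j=c$ or $u_i=c$. A datum has *size at most $F$* if $F$ bounds the following:

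- $\ell$, $N$, $b$, $1/(b-1)$ and $\sup|f|$;
- the degrees of the $g_j$ and the moduli of their coefficients;
- $1/\rho$, for a radius $\rho$ as in Lemma 4.1(3) for $\mathcal C_b\subset\mathcal C_{b'}$;
- the number of nondegenerate solutions in $\mathcal C_b$ of any system of $\ell$ basic equations.

By Lemma 4.1 and uniform finiteness, every datum has finite size.

### 4.2. Choosing a contour

**Lemma 4.2.** *Let $\Gamma$ be a Riemann surface, possibly disconnected. Let $u:\Gamma\to\Delta_b$ be proper and holomorphic, with area at most $p$ in the metric $\sum|du_i|^2$. Let $g$ be holomorphic, not identically zero on any component, and suppose $g$ takes almost every value at most $p$ times. Let $0<a<b$ and $\varepsilon>0$.*

*Then there is a set $T\subset\mathbb R$, covered by $\operatorname{poly}(p,1/\varepsilon,1/(b-a))$ unit intervals, such that*
$$\log|g|\bigl(\{|u|=s\}\bigr)\subset T$$
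*for all $s\in(0,a)$ outside a set of measure at most $\varepsilon$.*

*Proof.* Put $\sigma=(b-a)/4$. Push the area measure forward by $\log|g|$. Choose $J$ points of $\mathbb R$, with $1\le J\le1+p/\sigma^2$, so that each complementary open interval has mass at most $\sigma^2$.

Let $L(t)$ be the length of $\{\log|g|=t\}$. On almost every level, the total variation of $\arg g$ is at most $2\pi p$. By Cauchy–Schwarz,
$$\int L(t)^2\,dt\le2\pi p\cdot\operatorname{area}(\Gamma)\le2\pi p^2.$$
Put $\lambda=\min(\sigma,\varepsilon)/(2J)$. Every interval of length $1+2\pi p^2/\lambda^2$ contains a regular level with $L(t)\le\lambda$. Enclose each of the $J$ points in a closed interval of at most twice this length whose endpoints are such levels. Let $T$ be the union of these intervals.

Let $\Sigma$ be the preimage of a component of $[-\infty,\infty)\setminus T$. Its area is at most $\sigma^2$. The boundaries of all these sets $\Sigma$ have total length at most $\min(\sigma,\varepsilon)$. By the coarea formula, there is $s_0\in(b-\sigma,b)$ for which $\Sigma\cap\{|u|=s_0\}$ has length at most $\sigma$.

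Let $\Sigma'$ be a component of $\Sigma\cap\{|u|<s_0\}$. It is relatively compact. By the open mapping theorem, every real line meeting $u_i(\Sigma')$ also meets $u_i(\partial\Sigma')$. Since $\Sigma'$ is connected, projecting onto lines gives
$$\operatorname{osc}_{\Sigma'}|u|\le\max_i\operatorname{diam}u_i(\Sigma')\le\operatorname{length}(\partial\Sigma')\le2\sigma.$$

Now $s_0-a>3\sigma$. So if $\Sigma'$ meets $\{|u|<a\}$, its closure misses $\{|u|=s_0\}$, and therefore $\partial\Sigma'\subset\partial\Sigma$. Distinct such components have disjoint boundaries, since $\partial\Sigma$ consists of regular level curves. Their oscillations, summed over all $\Sigma$, are therefore at most $\varepsilon$. Their images under $|u|$ contain all the exceptional values of $s$. ∎

### 4.3. The Bézout bound

**Theorem 4.3.** *Let $\mathcal C\subset\mathbb C^\ell$ and $f$ be the product cell and the combined chain of at most $F$ data, each of size at most $F$. If $\deg P_i\le D$, then the system*
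$$P_1(f)=\dots=P_\ell(f)=0$$
*has at most $\operatorname{poly}_F(D)$ nondegenerate solutions in $\mathcal C$.*

*Proof.* Let $b$ be the least of the numbers $b$ of the factors. Choose equally spaced $b=a_0>\dots>a_\ell=1$. We show by induction on $k$ that a system of $k$ equations of degree at most $D$ and $\ell-k$ basic equations has at most $p_k$ nondegenerate solutions in $\mathcal C_{a_k}$, where $p_k$ is controlled.

For $k=0$ the system splits over the factors, so we may take $p_0=F^F$.

Let $k\ge1$, let $S$ be a finite set of nondegenerate solutions in $\mathcal C_{a_k}$, and put $h=P_k(f)$. By Lemma 4.1(1), the other $\ell-1$ equations define an analytic subset of $\mathcal X\cap\Delta_{a_{k-1}}$. It is a smooth curve at each point of $S$. Let $\Gamma$ be the normalization of the union of its irreducible components through $S$.

The map $u:\Gamma\to\Delta_{a_{k-1}}$ is proper, and $h$ and the $z_j$ are holomorphic on $\Gamma$. Neither $h$ nor any thin coordinate vanishes identically on a component. Outside a countable set, $\Gamma$ embeds in $\mathcal C_{a_{k-1}}$ and the $\ell-1$ equations have independent differentials along it.

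By induction, each $z_j$ and each $u_i$ takes almost every value at most $p_{k-1}$ times on $\Gamma$. In particular, $\Gamma$ has controlled area.

Apply Lemma 4.2 to every thin coordinate, with $a=(a_k+a_{k-1})/2$ and $\varepsilon=(a-a_k)/(2\ell)$. We obtain a set of $s\in(a_k,a)$ of positive measure for which, on $\gamma=\{|u|=s\}$, every thin $\log|z_j|$ takes its values in a controlled number of unit intervals. Choose such an $s$ that is a regular value of every $|u_i|$, and such that $\gamma$ avoids the exceptional countable set and the zeros of $h$.

Then $\gamma$ is covered by a controlled number of flat cubes of side $1/F$ centred on $\gamma$. By the definition of size, $f$ is defined on each cube. There $(\operatorname{Re}f,\operatorname{Im}f)$ satisfies the hypotheses of Theorem 1 with $\Lambda=O_F(1)$.

The domain $\{|u|<s\}$ is relatively compact, with piecewise analytic boundary contained in $\gamma$. The argument principle and the Petrov trick give
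$$\#S\le\frac1{2\pi}\int_\gamma|d\arg h|
=\frac1{2\pi}\int_0^\pi\#\{z\in\gamma:\operatorname{Im}(e^{-i\theta}h(z))=0\}\,d\theta.$$
For almost every $\theta$, each point counted on the right is an isolated solution of the following real system: the $\ell-1$ equations, one equation $|u_i|^2=s^2$, and $\operatorname{Im}(e^{-i\theta}h)=0$. After clearing denominators, these are polynomial equations of degree at most $\max(D,2)$ in $\operatorname{Re}f$ and $\operatorname{Im}f$. Theorem 1 gives a controlled bound in each cube, which completes the induction. ∎

## 5. From Bézout bounds to sharpness

Let $\mathcal G_1\subset\mathcal G_2\subset\cdots$ be collections of nonempty closed $C^1$ submanifolds of Euclidean spaces. Assume that members of $\mathcal G_F$ have ambient dimension at most $F$, and that together they generate an o-minimal expansion $\mathcal S$ of the real field.

An *existential set of complexity $(F,D)$* is a linear image of
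$$(G_1\times\dots\times G_q\times\mathbb R^e)\cap\{P=0\},$$
where $G_i\in\mathcal G_F$, the total ambient dimension is at most $F$, and $\deg P\le D$. With controlled complexity, these sets are closed under products, binary unions and intersections, linear images, and imposing a polynomial equation or inequality.

**Theorem 5.1.** *Suppose that:*

- **(H1)** *existential sets of complexity $(F,D)$ have at most $\operatorname{poly}_F(D)$ components;*
- **(H2)** *the normal bundle of each $G\in\mathcal G_F$ is existential of complexity $(O_F(1),O_F(1))$.*

*Then $\mathcal S$ is sharp, with a filtration in which existential sets of complexity $(F,D)$ are controlled.*

The proof draws on Wilkie's approximation of boundaries [W] and on the use of limit sets by Gabrielov [G]. As in [BV], we allow connected components to be selected at no cost.

### 5.1. Limit sets

A *limit set of complexity $(F,D)$* is a Hausdorff limit of uniformly bounded sets $\overline{E_{t_i}}$, where the $E_{t_i}$ are fibres of one existential set $E$ of that complexity. The empty set is treated as an isolated point for Hausdorff convergence.

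We use the following theorem [vdD2; see also LS]. In an o-minimal expansion of the real field, a Hausdorff limit of compact sets of dimension at most $k$ from one definable family is definable and has dimension at most $k$.

Thus limit sets are definable. By (H1), they have a controlled number of components.

Limit sets are closed, with controlled complexity, under products, binary unions and linear images. They are also closed under intersection. Indeed, if $\overline{E_{t_i}}\to A$ and $\overline{E'_{t_i'}}\to A'$, and if $\eta_i\to0$ slowly enough, then the closures of
$$\{x\in E_{t_i}:\exists x'\in E'_{t_i'},\ |x-x'|<\eta_i\}$$
converge to $A\cap A'$.

In the same way, each fibre $A_s$ of a limit set is a limit of the sets
$$\{x:\exists s',\ (x,s')\in E_{t_i},\ |s'-s|<\eta_i\}.$$
These are fibres of one existential set, with parameters $(t,s,\eta)$. By a diagonal argument, *every Hausdorff limit of fibres of a limit set is a controlled limit set*.

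In the next three lemmas, all given sets are limit sets, and all sets produced are controlled limit sets.

**Lemma 5.2.** *The boundary of $A\subset\mathbb R^n$ lies in a set of dimension less than $n$.*

*Proof.* Write $A=\lim\overline{E_{t_i}}$, where
$$E=\{(\mathbf x(z),\mathbf t(z)):z\in G,\ P(z)=0\}.$$
Here $\mathbf x,\mathbf t$ are linear, and $G$ is a product of generators and a Euclidean space. For $\eta>0$ put
$$g(z)=P(z)^2+|\mathbf t(z)-t|^2+\eta|z|^2,\qquad K=G\cap\{g\le s\}.$$
The set $K$ is compact. If $s=\eta R^2$ and $\eta\downarrow0$, it decreases to $G\cap\{P=0,\ \mathbf t=t,\ |z|\le R\}$. Taking $R$ large and then $\eta$ small makes $\mathbf x(K)$ arbitrarily close to $\overline{E_t}$. A slight increase makes $s$ a regular value of $g|_G$, by the definable Sard theorem. So there are parameters $(t_i,\eta_i,s_i)$, with $s_i$ regular, for which $\mathbf x(K_i)\to A$.

Let $B$ consist of the points $\mathbf x(z)$, $z\in K$, for which there are a unit vector $\alpha$ and a number $\beta$ with
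$$\mathbf x^*\alpha-\beta\nabla g(z)\perp T_zG,\qquad \beta\,(g(z)-s)=0.$$
By (H2), these sets $B$ are fibres of one controlled existential set.

The set $B_i$ consists of the critical values of $\mathbf x$ on $G\cap\{g<s_i\}$ and on $G\cap\{g=s_i\}$. So $\dim B_i<n$, and $B_i$ contains the boundary of $\mathbf x(K_i)$. Every ball about a boundary point of $A$ eventually meets both $\mathbf x(K_i)$ and its complement, and hence meets $B_i$. A subsequential limit of the $B_i$ is the required set. ∎

**Lemma 5.3.** *Let $H\subset\mathbb R^k\times\mathbb R^m$ have dimension at most $k$. There is $C\subset\mathbb R^k$, of dimension less than $k$, such that locally over $\mathbb R^k\setminus C$ the set $H$ is a finite, possibly empty, union of disjoint continuous graphs.*

*Proof.* We may assume $k\ge1$. Let $B$, of dimension at most $k+m$, contain the boundary of
$$A=\{(x,y+v,r):(x,y)\in H,\ |v|\le r\le1\}.$$
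Define the limit sets
$$C'=\{(x,v,r):|v|\le r\le1,\ \exists y\in H_x,\ (x,y+v,r)\in B\},$$
$$C''=\{(x,\varepsilon):0\le\varepsilon\le1,\ \exists y,y'\in H_x,\ |y-y'|=\varepsilon\}.$$

For $x$ outside a set of dimension less than $k$, the fibre $H_x$ is finite and $\dim B_x\le m$. Hence $\dim C'\le k+m$ and $\dim C''\le k$. So generic fibres $C'_{v,r}$ and $C''_\varepsilon$ have dimension less than $k$. Choose such parameters $(v_i,r_i)\to0$ with $|v_i|<r_i$, and $\varepsilon_i\downarrow0$, along which the fibres converge to $C_1$ and $C_2$. Put $C=C_1\cup C_2$.

The map $x\mapsto H_x$ is upper semicontinuous by compactness. Suppose lower semicontinuity fails at $x_0$. Then there are $y_0\in H_{x_0}$ and $x_j\to x_0$ such that the sets $H_{x_j}$ avoid a fixed ball about $y_0$. For large $i$, the point $(x_0,y_0+v_i,r_i)$ lies in $A$, while the points $(x_j,y_0+v_i,r_i)$ do not. It therefore lies in $B$, and so $x_0\in C_1$. Thus $H_x$ varies continuously outside $C_1$.

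If $x_0\notin C_2$, some ball $U$ about $x_0$ misses $C''_{\varepsilon_i}$ for all large $i$. The definable set
$$\{|y-y'|:x\in U,\ y,y'\in H_x\}$$
omits these $\varepsilon_i$. By o-minimality it omits an interval $(0,\varepsilon_0)$. So near any $x_0\notin C$, the fibres are finite, uniformly separated and continuous. The lemma follows. ∎

By passing to a graph, the lemma applies to any linear map to $\mathbb R^k$. We also recall that a definable set $B\subset\mathbb R^n$ with $\dim B\le k\le n$ admits a linear map to $\mathbb R^k$ with finite fibres on $B$. This follows by iterating the good directions lemma [vdD1, Ch. 7, §4].

**Lemma 5.4.** *If $A\subset B\subset\mathbb R^n$ and $\dim B\le k\le n$, there is $B'\subset B$, of dimension less than $k$, such that $1_A$ is locally constant on $B\setminus B'$.*

*Proof.* Choose a linear map $\lambda$ to $\mathbb R^k$ with finite fibres on $B$. Let $C$ be the union of the sets given by Lemma 5.3 for $A$ and for $B$. Locally outside $C$, each sheet of $A$ is a sheet of $B$. Take $B'=B\cap\lambda^{-1}(C)$. ∎

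### 5.2. Projections

Put $I=[-1,1]$ and $J=(-1,1)$. Call $X\subset J^n$ *subordinate* to a finite family $\mathcal A$ of limit sets in $I^n$ if $1_X$ is constant on every connected subset of $J^n$ on which all the functions $1_A$, $A\in\mathcal A$, are constant.

**Lemma 5.5.** *Suppose $X\subset J^{n+1}$ is subordinate to $p$ limit sets of complexity $(F,D)$. Then its projection to $J^n$ is subordinate to at most $(n+1)p^2$ controlled limit sets.*

*Proof.* Fix two members $A,A'$ of the family, possibly equal. We construct controlled limit sets
$$I^n=B_n\supset\dots\supset B_0\supset B_{-1}=\emptyset,\qquad\dim B_k\le k.$$

Given $B_k$, Lemma 5.4 provides $H\subset B_k\times I$, of dimension at most $k$, such that $1_A$ and $1_{A'}$ are locally constant on $(B_k\times I)\setminus H$. Enlarge $H$ by $B_k\times\{\pm1\}$. A second application provides $H'\subset H$, of dimension less than $k$, such that both functions are locally constant on $H\setminus H'$.

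Choose a linear $\lambda:\mathbb R^n\to\mathbb R^k$ with finite fibres on $B_k$. Apply Lemma 5.3 to $\lambda|_{B_k}$ and to $(\lambda\circ\operatorname{pr})|_H$, and let $C$ be the union of the resulting sets. Put
$$B_{k-1}=\operatorname{pr}(H')\cup\bigl(B_k\cap\lambda^{-1}(C)\bigr).$$

Locally outside $C$, each sheet of $H$ projects homeomorphically onto a sheet of $B_k$. So $H$ is a finite covering over $B_k\setminus B_{k-1}$. Over any connected $T\subset B_k\setminus B_{k-1}$, it consists of the graphs of continuous functions
$$-1=h_0<\dots<h_r=1.$$
Both $1_A$ and $1_{A'}$ are constant on each graph and on each band between consecutive graphs.

Let $\mathcal B$ consist of all the $B_k$, for all pairs $A,A'$. Let $T\subset J^n$ be connected, with all indicators of $\mathcal B$ constant on it. Then the preceding description holds over $T$ for every pair.

In particular, the boundary points in $J$ of the fibres of each $A$ form continuous graphs over $T$. Any two such graphs, from any two members of the family, are equal or disjoint. Together they cut $T\times J$ into connected graphs and bands on which every $1_A$ is constant. The set $X\cap(T\times J)$ is a union of these pieces, so its projection is $T$ or empty. ∎

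*Proof of Theorem 5.1.* Let $\theta:\mathbb R^n\to J^n$ apply $x\mapsto x/\sqrt{1+x^2}$ in each coordinate. Put a definable $X\subset\mathbb R^n$ in $\Omega_{F,D}$ if $n\le F$ and $\theta(X)$ is subordinate to at most $(D+2)^{c_F}$ limit sets, each of complexity $(c_F,(D+2)^{c_F})$. The integers $c_F$ are chosen recursively to increase fast enough.

Axiom (S1) holds because limit sets in $\mathbb R$ have a controlled number of boundary points. For (S2) and (S3), complements use the same family, unions and intersections use the union of the two families, and products with $\mathbb R$ use products with $I$. Projections are handled by Lemma 5.5.

If $X$ is an algebraic set or a generator, then $X$ is closed. So $\theta(X)$ is subordinate to the single limit set $\overline{\theta(X)}$. This gives (S4) and $\mathcal G_F\subset\Omega_{O_F(1),1}$. Consequently the filtration exhausts $\mathcal S$, and existential sets are controlled. ∎

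## 6. Proofs of Theorems 2 and 3

### 6.1. Sharpness of $\mathbb R_{\rm LN}$

For a datum $(\mathcal C,b,f)$ put
$$Q=\prod_j\bigl(|r_j|^2-|z_j|^2\bigr)\prod_{z_j\text{ thin}}\bigl(|z_j|^2-|r_j^-|^2\bigr),$$
with $r_j^-=0$ for punctured discs. This is a polynomial in $f$ and $\bar f$. Its factors are positive and bounded on $\mathcal C$. Induction on $\ell$ shows that $\{Q\ge\varepsilon\}$ is compact in $\mathcal C$ for every $\varepsilon>0$. Hence
$$G=\{(f(z),1/Q(z)):z\in\mathcal C\}\subset\mathbb C^N\times\mathbb R$$
is a closed analytic submanifold.

Let $\mathcal G_F$ consist of those $G$ whose datum has size at most $F$ and whose ambient dimension is at most $F$. They are definable in $\mathbb R_{\rm an}$ by Lemma 4.1, and the structure they generate contains $\mathbb R_{\rm LN}$.

By the chain equations, differentiation with respect to $\operatorname{Re}\zeta_j$ and $\operatorname{Im}\zeta_j$ gives a frame of $TG$ consisting of polynomial vector fields of degree $O_F(1)$. This proves (H2).

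For (H1), let $G$ now be a product of generators and $\mathbb R^e$. Choose points $y_1,\dots,y_p$ in distinct components of $G\cap\{P=0\}$, and choose $R>\max|y_i|$. Put $\varphi=P^2+\eta|y|^2$.

As $\eta\downarrow0$, the compact sets $G\cap\{\varphi\le\eta R^2\}$ decrease to $G\cap\{P=0,\ |y|\le R\}$. A decreasing intersection of continua is connected. So for small $\eta$, the $y_i$ lie in distinct relatively compact components of $G\cap\{\varphi<\eta R^2\}$. After adding a small generic linear function, $\varphi|_G$ is Morse and has a local minimum in each of these components.

Write the critical point equations in the polynomial frame and clear the denominators $Q$. We obtain $2\ell+e$ polynomial equations of degree $O_F(D+1)$ in $f(z)$, $\overline{f(z)}$ and $x\in\mathbb R^e$. They have at least $p$ nondegenerate solutions. Rescale $x$ so that these solutions have $|x_i|<1$. This does not change the degrees.

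As in [BD], introduce the reflection $f^\dagger(w)=\overline{f(\bar w)}$. The reflection of a datum is a datum of the same size. Replace $\overline{f(z)}$ by $f^\dagger(w)$, and let $x$ range over the complex unit polydisc. The real solutions become nondegenerate complex solutions with $w=\bar z$. By Theorem 4.3, $p$ is controlled.

Thus (H1) holds, and Theorem 5.1 shows that $\mathbb R_{\rm LN}$ is sharp.

### 6.2. Pfaffian closure

Let $\mathcal S$ be sharp. Let $\omega$ be a nowhere vanishing definable $C^1$ one-form on an open set $U$. A *Rolle leaf* of $\omega$ is a connected $C^1$ hypersurface $L$, closed in $U$ and with $TL=\ker\omega$, such that every $C^1$ path in $U$ with endpoints on $L$ is somewhere tangent to $\ker\omega$.

Put $\mathcal S_0=\mathcal S$, and let $\mathcal S_{i+1}$ be the expansion of $\mathcal S_i$ by all its Rolle leaves. The *Pfaffian closure* is $\bigcup_i\mathcal S_i$. It is o-minimal and defines the functions of Pfaffian chains over $\mathcal S$ [Sp].

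The next lemma is Khovanskii's argument [Kh, Sp] with complexities tracked.

**Lemma 6.1.** *Let $X$ and $\omega_1,\dots,\omega_q$ have complexity $(F,D)$ in $\mathcal S$, with $q\le F$. If $L_i$ is a Rolle leaf of $\omega_i$, then $X\cap L_1\cap\dots\cap L_q$ has a controlled number of components.*

*Proof.* We induct on $\dim X+q$. Intersect $X$ with the domains of the forms. Partition it into $O_F(1)$ controlled $C^1$ manifolds $M$ on which every subfamily of the restricted forms has constant rank.

On one such $M$, choose a maximal independent subfamily, and let $L$ be the intersection of $M$ with the corresponding leaves. The remaining forms vanish on $TL$. Since they are $C^1$, uniqueness for differential equations shows that each remaining leaf meets $L$ in an open and closed subset. So we may discard those leaves and assume that the forms are independent on $M$.

If $\dim M>q$, apply Lemma 2.1 to $TM\cap\bigcap_i\ker\omega_i$ and use induction.

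If $\dim M=q>0$, then $M\cap L_1\cap\dots\cap L_{q-1}$ is a curve transverse to $\ker\omega_q$. By the Rolle property, each of its components meets $L_q$ at most once. Induction applies again.

If $\dim M=q=0$, apply (S1) to the coordinate projections of $M$. ∎

**Lemma 6.2.** *For every $F$ there is $F'$ such that each $X\subset\mathbb R^n$ in $\Omega_{F,F}$ is a union of at most $F'$ images of $C^1$ maps $\mathbb R^n\to\mathbb R^n$ with graphs in $\Omega_{F',F'}$.*

*Proof.* Otherwise choose counterexamples $X_i$ for $F'=i$. A nonprincipal ultraproduct of the structures $(\mathbb R,+,\cdot,<,X_i)$ is o-minimal. Indeed, for each formula, sharpness bounds the number of boundary points of the subsets of $\mathbb R$ it defines, uniformly in $i$ and the parameters.

In the ultraproduct, $C^1$ cell decomposition expresses the distinguished set as a finite union of images of definable, everywhere defined $C^1$ maps. By Łoś's theorem, the same formulas, with suitable parameters, do this for almost all $X_i$. Their complexities are bounded independently of $i$, a contradiction. ∎

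*Proof of Theorem 2.* We first treat $\mathcal S_1$. Let $\mathcal G_F$ consist of two kinds of closed $C^1$ manifolds:

- graphs in $\Omega_{F,F}$ of $C^1$ maps between Euclidean spaces;
- sets $\{(x,\psi(x)):x\in L\}$, where $L$ is a Rolle leaf of a form $\omega$ on $U$, the function $\psi:U\to\mathbb R$ is $C^1$ with closed graph, and the graphs of $\omega$ and $\psi$ lie in $\Omega_{F,F}$.

Such a $\psi$ exists for every definable open $U$, because its complement is the zero set of a definable $C^1$ function [DM, 4.22]. With Lemma 6.2, this shows that the $\mathcal G_F$ generate $\mathcal S_1$.

The preimage of a Rolle leaf under a coordinate projection is a Rolle leaf. So Lemma 6.1 gives (H1).

The normal bundle of a generator $G\subset\mathbb R^m$ has the form $(G\times\mathbb R^m)\cap Y$, where $Y$ is definable in $\mathcal S$ with complexity bounded in terms of $F$. By Lemma 6.2, $Y$ is existential with bounded complexity. This gives (H2).

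So $\mathcal S_1$ is sharp by Theorem 5.1. Iterating, we obtain sharp filtrations $\Omega^i$ on all the $\mathcal S_i$. By Lemma 6.2 and the last assertion of Theorem 5.1,
$$\Omega^i_{F,F}\subset\Omega^{i+1}_{F',F'}\qquad\text{for some }F'=F'(i,F).\tag{4}$$

Finally, let $\mathcal G_F$ consist of the graphs of $C^1$ maps between Euclidean spaces that lie in $\Omega^i_{F,F}$ for some $i\le F$. By Lemma 6.2 these generate the Pfaffian closure. By (4), all members of $\mathcal G_F$ have bounded complexity in the single sharp structure $\mathcal S_F$. In that structure, Lemma 6.1 with $q=0$ gives (H1), and Lemma 6.2 gives (H2). A last application of Theorem 5.1 completes the proof. ∎

Theorem 3 follows from §6.1 and Theorem 2. ∎
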